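\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bW}{\mathbf W}
\newcommand{\bH}{\mathbf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
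\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title[Bergman kernels and Hecke eigenforms]{Sup-norms of Bergman kernels and Hecke eigenforms on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the asymptotic size of the Bergman kernel on every irreducible arithmetic quotient of a bounded symmetric domain. Its supremum is $(c_m+o(1))m^{n+d/2}$, where $n$ is the dimension, $d$ is the dimension of the largest boundary cone, and $c_m$ is a periodic sequence given by theta series. We then prove that individual Hecke eigenforms are smaller than this by a power of the weight, uniformly up to the cusps. The saving holds for all eigenforms on unitary and Hilbert--Siegel Shimura varieties, in particular on all congruence ball quotients, and for tempered eigenforms on every Shimura variety.
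\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\bG$ be a connected adjoint $\Q$-simple group such that the symmetric space $D=G/K$ of $G=\bG(\R)^+$ is a bounded symmetric domain of dimension $n\ge1$. Fix a $G$-equivariant Hermitian holomorphic line bundle $(\cL,h)$ on $D$, some positive power of which is a positive power of the canonical bundle, and put $\omega=\mathrm{Ric}(h)$. For an arithmetic group $\Gamma\subset\bG(\Q)\cap G$, the Bergman kernel function of the orbifold $X=\Gamma\backslash D$ is
$$\rho_m(z)=\sum_i|F_i(z)|^2=\sup_{\|F\|_2=1}|F(z)|^2 .$$
Here $\{F_i\}$ is an orthonormal basis of $H^0_{L^2}(X,\cL^m)$ for the volume form $\omega^n/n!$, and $|\cdot|$ is the norm of $h^m$. For large $m$ this space is a space of cusp forms. Thus $\sup_X\rho_m$ is the best bound for $\|F\|_\infty^2$ that is valid for all normalized cusp forms of the given weight.

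On a compact manifold $\rho_m\sim(m/2\pi)^n$ by Tian's theorem \cite{Ti}, and compact orbifolds were treated by Dai--Liu--Ma \cite{DLM}. Cusps change the order of growth. In dimension one it becomes $m^{3/2}$ \cite{FJK}, with a leading term computed by Auvray--Ma--Marinescu \cite{AMM}. Zhou \cite{Zh} proved that $\sup\rho_m=c_mm^{n+1/2}+O(m^n)$ on noncompact ball quotients, with $c_m$ periodic, and proposed an extension to general Shimura varieties. For Siegel modular varieties the order of magnitude $m^{3n/2}$ was conjectured by Das--Krishna \cite{DK} and established in the work of Kramer--Mandal \cite{KM} and Das \cite{Da}. The existence of an asymptotic formula, and the Hermitian and orthogonal cases, are raised as problems in \cite{Da}. See \cite{AB,ABR} for upper bounds in the Hilbert and Picard cases.

Our first result treats all Shimura varieties. The exponent is governed by the following invariant.

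\begin{definition}
If $X$ is not compact, $d$ is the dimension of the center of the unipotent radical of the stabilizer of a minimal rational boundary component. If $X$ is compact, $d=0$.
\end{definition}

\begin{thm}\label{thmA}
There is a periodic sequence of positive numbers $c_m$, given by \eqref{cm} below, such that
$$\sup_X\rho_m=(c_m+o(1))\,m^{n+\frac d2}\qquad\text{as }m\to\infty .$$
If $\Gamma$ is neat, then $c_m$ does not depend on $m$.
\end{thm}

\begin{rmk}
For noncompact ball quotients $d=1$. For a Hermitian form of Witt index $r$ over an imaginary quadratic field, $d=r^2$. We have $d=n$ for Hilbert and Siegel modular varieties, for rational quadratic forms of signature $(n,2)$ and Witt index two, and for groups of type $E_7$ and rational rank three.
\end{rmk}

For the Siegel modular group, the constant is the solution of an extremal problem for lattices.

\begin{coro}\label{corS}
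Let $n=g(g+1)/2$. Let $\{F_i\}$ be an orthonormal basis of the cusp forms of weight $k$ for $\mathrm{Sp}_{2g}(\Z)$, with respect to $\det Y^{k-g-1}dX\,dY$. As $k\to\infty$ through even integers,
$$\sup_{X+iY}\ \det Y^k\sum_i|F_i(X+iY)|^2\sim2^{-n-\frac g2-1}\Big(\frac k\pi\Big)^{\frac{3n}2}\max_\Lambda\frac{|\Aut\Lambda|}{(\det\Lambda)^{(g+1)/2}},$$
where $\Lambda$ runs over the even positive definite lattices of rank $g$, and $\det\Lambda$ is the Gram determinant.
\end{coro}

In arithmetic one wants to bound individual Hecke eigenforms. The sup-norm problem in the weight aspect asks for a power saving over the bound that the Bergman kernel gives. To state our result, fix a compact open subgroup $K_f\subset\bG(\A_f)$ and let
$$X=\bG(\Q)^+\backslash D\times\bG(\A_f)/K_f,$$
which is a finite union of quotients $\Gamma\backslash D$. A \emph{Hecke eigenform} is an element of $H^0_{L^2}(X,\cL^m)$ that is an eigenvector of the spherical Hecke algebras at all primes outside a fixed finite set. It is \emph{tempered} if its Satake parameters at these primes are unitary.

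\begin{thm}\label{thmB}
There are constants $\delta,C>0$ with the following property. Let $m$ be large, and let $F\in H^0_{L^2}(X,\cL^m)$ be a Hecke eigenform with $\|F\|_2=1$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\bG$ is of type $A$;
\item[(b)] $\bG$ is the restriction of scalars of $\mathrm{PGSp}_{2g}$ from a totally real field;
\item[(c)] $\bG$ is arbitrary and $F$ is tempered.
\end{enumerate}
Then
$$\sup_X|F|^2\le C\,m^{n+\frac d2-\delta}.$$
In cases (a) and (c) we also have $\sup_{X_0}|F|^2\le C_{X_0}m^{n-\delta}$ for every compact set $X_0\subset X$.
\end{thm}

Case (a) contains all congruence ball quotients, compact or not. In cases (a) and (b) nothing is assumed about $F$, so lifts are allowed. For a Siegel eigenform of degree $g$ and even weight $k$ we get $\|F\|_\infty\le Ck^{3g(g+1)/8-\delta/2}$.

Much stronger bounds are known in dimension one \cite{Xi,DS,KS}. For Siegel forms of degree two there is a power saving on compact sets \cite{DK}, and a global one under the generalized Riemann hypothesis \cite{CMS}. Lifts are studied in \cite{Bl}. Apart from lifts, we know of no earlier unconditional global power saving on an irreducible domain of dimension at least two.

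\begin{rmk}
Theorem \ref{thmB} does not cover nontempered eigenforms on the groups outside (a) and (b), and our $\delta$ is small. Since the Bergman space has dimension $O(m^n)$, Theorem \ref{thmA} shows that some normalized eigenform has $\|F\|_\infty\ge cm^{d/4}$. In the Siegel case this is the order of magnitude conjectured by Blomer \cite{Bl}.
\end{rmk}

To prove Theorem \ref{thmA} we write $\rho_m$ as a Poincar\'e series of peak sections of $D$. Counting short loops shows that the maximum lies at height about $m$ above a minimal boundary component. There the series has a Gaussian scaling limit.

Theorem \ref{thmB} uses the amplification method of Iwaniec--Sarnak \cite{IS}, in the form of a mass estimate as in Bourgain--Lindenstrauss \cite{BL}. We choose scales as in Blomer--Maga \cite{BM} and Marshall \cite{Ma}. The main difficulty is that the Hecke translates that return to a point may fill up a large subgroup. For $U(n,1)$ this subgroup violates the smallness condition that the usual amplifier requires \cite{Ma}. De Faveri--Shem-Tov \cite{FS} recently overcame an obstruction of this kind for a family of lifts on $SO(4,1)$. Our amplifiers are not bi-invariant, and they are supported essentially on sets that the large subgroup moves off themselves. In type $A$ they come from an identity for sums over lattices and its dual. The identity is a version of the unramified computations of Murase--Sugano \cite{MS}, and we prove it directly.

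Section \ref{secpre} recalls the facts we need about peak sections and boundary components. Section \ref{secmodel} describes the scaling limit at a cusp. Theorem \ref{thmA} and Corollary \ref{corS} are proved in Section \ref{secloc}, and Theorem \ref{thmB} in Section \ref{sechecke}.

\section{Preliminaries}\label{secpre}

Throughout, $m$ is large, $\eps=m^{-1/2}$ and $\be(t)=e^{2\pi it}$. The letters $c,C$ denote positive constants that do not depend on $m$, $F$ or the prime $p$. We write $\fg$ for the Lie algebra of $G$.

The reproducing kernel of $H^0_{L^2}(D,\cL^m)$ is a constant times the $m$-th power of a fixed kernel \cite{FK}. Hence the unit peak section $S_z$ at $z\in D$ satisfies $\langle S_z,gS_z\rangle=\kappa_z(g)^m$ for a smooth function $\kappa$ on $D\times G$ that does not depend on $m$. It has the following standard properties.
\begin{enumerate}
\item[(K1)] $\kappa_{g'z}(g'gg'^{-1})=\kappa_z(g)$. If $kz=z$, then $\kappa_z(gk)=\kappa_z(g)\chi_z(k)$ for a unitary character $\chi_z$.
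\item[(K2)] $|\kappa_z(g)|\le\exp(-c\min(r,r^2))$, where $r=\dist(z,gz)$.
\item[(K3)] $\log\kappa_z(\exp A)=2\pi i\mu_z(A)-\frac12|A|_z^2+O(|A|^3)$ as $A\to0$ in $\fg$, locally uniformly in $z$.
\end{enumerate}
Here $\mu:D\to\fg^*$ is the equivariant moment map. If $\omega=i\sum g_{j\bar k}dz_j\wedge d\bar z_k$ and $A^j$ are the components at $z$ of the vector field of $A$, then $|A|_z^2=\sum g_{j\bar k}A^j\bar A^k$.

The Bergman kernel of $X$ is the Poincar\'e series of that of $D$ (Godement \cite{Go}; see also \cite{ILMM,Su}):
\begin{equation}\label{poincare}
\rho_m(z)=\rho^D_m\sum_{\gamma\in\Gamma}\kappa_z(\gamma)^m,\qquad\text{where the constant }\rho^D_m\sim(m/2\pi)^n .
\end{equation}
We also use the mean value inequality for holomorphic sections of $\cL^m$ on $D$:
\begin{equation}\label{mean}
|F(z)|^2\le Cm^n\int_{B(z,\eps)}|F|^2 .
\end{equation}

Suppose now that $X$ is not compact. Then $G$ has no compact factor. The facts below can be found in \cite{BB} and \cite[Chapter III]{AMRT}.

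The rational root system is of type $C_s$ or $BC_s$. Its positive roots are $\epsilon_i\pm\epsilon_j$ $(i<j)$, $2\epsilon_i$, and possibly $\epsilon_i$. We regard them as characters of the identity component $A_0$ of a maximal $\Q$-split torus, and we choose a base point $o\in D$ whose Cartan involution preserves $A_0$. Let $a_t\in A_0$ be the element with $\epsilon_i(a_t)=\sqrt t$ for all $i$. It defines a rational grading
$$\fg=\fg_{-2}\oplus\dots\oplus\fg_2,\qquad\Ad a_t=t^{j/2}\text{ on }\fg_j .$$
Put $\fu=\fg_2$ and $\fv=\fg_1$. The parabolic subgroup $\bP=\bW\bM$ with Lie algebra $(\fu\oplus\fv)\oplus\fg_0$ is the stabilizer of a minimal rational boundary component. The center $\mathbf U$ of $\bW$ has Lie algebra $\fu$, so $d=\dim\fu$. We write $P,W,M,U$ for the groups of real points that lie in $G$, we identify $U$ with $\fu$, and we put $D_M=Mo$.
\begin{enumerate}
\item[(P1)] The map $W\times D_M\to D$ is a diffeomorphism, and the projection $D\to D_M$ does not increase distances. For $x\in D_M$ the spaces $\fu,\fv,\fg_0$ are orthogonal for $|\cdot|_x$.
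\item[(P2)] There is a homomorphism $\mathrm{SL}_2(\R)\to G$ that sends $\mathrm{diag}(t^{1/2},t^{-1/2})$ to $a_t$ and $\mathrm{SO}(2)$ into $K$.
\item[(P3)] There are an open self-dual cone $\Omega\subset\fu$, homogeneous under $M$, and a $P$-equivariant map $y:D\to\Omega$ such that, for $u\in\fu$, the point $\exp(iu)z$ of the compact dual lies in $D$ exactly when $y(z)+u\in\Omega$.
\end{enumerate}

Write $\Gamma_P=\Gamma\cap P$, and define $\Gamma_W$ and $\Gamma_U$ likewise. Let $\Gamma_U^*\subset\fu^*$ be the dual lattice and $\Omega^*$ the open dual cone. For large $m$ the Bergman space is the finite-dimensional space of cusp forms \cite{BB,Mu}. So its elements are bounded and have Fourier--Jacobi expansions
$$F=\sum_{T\in\Gamma_U^*\cap\Omega^*}F_T,\qquad\exp(u)^*F_T=\be(T(u))F_T .$$
The last relation extends to complex $u$. We use it to compare the points $z$ and $\exp(-iy(z)/2)z$. The resulting change in the metric $h$ does not depend on $z$, because $P$ is transitive on $D$. Thus
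\begin{equation}\label{decay}
|F_T(z)|\le C^me^{-\pi T(y(z))}\|F\|_\infty .
\end{equation}

A Siegel set $\fS$ consists of points $z=qao$. Here $q$ lies in a compact subset of the minimal rational parabolic subgroup, $a\in A_0$, and the numbers $y_i=\epsilon_i(a)^2$ satisfy $y_i\ge cy_{i+1}$ and $y_s\ge c$. The elements $a^{-1}qa$ are then bounded. By reduction theory \cite{Bo}, only finitely many $\gamma\in\Gamma$ satisfy $\gamma\fS\cap\fS\ne\emptyset$. Moreover, $D=\Gamma\mathcal C\fS$ for some $\fS$ and some finite set $\mathcal C\subset\bG(\Q)\cap G$. It is therefore enough to study $\rho_m$ on $\fS$ for each of the groups $g^{-1}\Gamma g$ with $g\in\mathcal C$.

If $X$ is compact, we set $P=M=G$, $W=\{1\}$, $a_t=1$ and $\mathcal C=\{1\}$, and we take $\fS$ compact. With these conventions the proof of Theorem \ref{thmA} covers this case too.

Finally, fix a lattice $\fg_\Z\subset\fg_\Q$ that is closed under brackets and is the sum of its intersections with the weight spaces of $A_0$. The \emph{denominator} of $g\in\bG(\A_f)$ is the least positive integer $q$ for which $q\Ad g$ and $q\Ad g^{-1}$ are integral.

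\section{Bergman kernels on the model cusp}\label{secmodel}

For $x\in D_M$ let $T_x=\mu_x|_{\fu}$.

\begin{lmm}\label{moment}
The map $x\mapsto T_x$ is an $M$-equivariant submersion from $D_M$ to $\fu^*$, and $\mu_x(\fv)=0$ for $x\in D_M$.
\end{lmm}

\begin{proof}
The map $z\mapsto\mu_z|_\fu$ is the moment map of the free action of $U$ on $D$, so it is a submersion. It is $W$-invariant, since $W$ centralizes $U$. This proves the first claim. The image of $-1\in\mathrm{SL}_2(\R)$ in (P2) acts as $(-1)^j$ on $\fg_j$ and fixes $D_M$ pointwise. It therefore preserves $\mu_x$, which proves the second.
\end{proof}

Let $\bar\gamma$ be the image in $M$ of $\gamma\in\Gamma_P$. These images form an arithmetic, hence discrete, group $\bar\Gamma$. For $w\in W$, $x\in D_M$ and $Z\in\fg_0$ put
$$z_m(w,x,Z)=w\,a_m\exp(\eps Z)\,x .$$
Define $u_\gamma\in\fu$ and $v_\gamma\in\fv$ by $w^{-1}\gamma w=\exp(u_\gamma+v_\gamma)\bar\gamma$. If $\bar\gamma x=x$, write $Z'=\Ad(\bar\gamma)Z$ and consider the Gaussian
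$$f_\gamma(u)=\exp\Big(\pi i\mu_x\big([u,Z+Z']-[Z,Z']\big)-\tfrac12\big(|u|_x^2+|v_\gamma|_x^2+|Z'-Z|_x^2\big)\Big),\qquad u\in\fu .$$

\begin{lmm}\label{gauss}
Fix $\gamma\in\Gamma_P$. Suppose that $\bar\gamma x=x$ and that $w$, $x$, $Z$ and $\eps u$ stay in compact sets. Then, with $z=z_m(w,x,Z)$,
$$\kappa_z(\exp(u)\gamma)^m=\chi_x(\bar\gamma)^m\,\be\big(T_x(u+u_\gamma)\big)f_\gamma(\eps u)+O(\eps).$$
\end{lmm}

\begin{proof}
Put $A=\eps(u+u_\gamma)+v_\gamma$. By (K1),
$$\kappa_z(\exp(u)\gamma)=\chi_x(\bar\gamma)\,\kappa_x\big(e^{-\eps Z}e^{\eps A}e^{\eps Z'}\big).$$
The logarithm of the argument on the right is
$$\eps(A+Z'-Z)+\tfrac12\eps^2\big([A,Z+Z']-[Z,Z']\big)+O(\eps^3).$$
The functional $\mu_x$ kills $Z'-Z$, since $\bar\gamma$ fixes $x$, and it kills $\fv$ by Lemma \ref{moment}. Now apply (K3) and the orthogonality in (P1).
\end{proof}

Normalize the Lebesgue measure on $\fu$ so that $\Gamma_U$ has covolume one. When $T_x\in\Gamma_U^*$, define
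\begin{equation}\label{theta}
\Theta^\Gamma_m(w,x,Z)=\sum_{\gamma\in\Gamma_U\backslash\Gamma_P,\ \bar\gamma x=x}\chi_x(\bar\gamma)^m\,\be(T_x(u_\gamma))\int_\fu f_\gamma(u)\,du .
\end{equation}
Only finitely many $\bar\gamma$ occur, and for each of them $v_\gamma$ runs over a translate of a lattice in $\fv$. So the series converges absolutely, and uniformly on compact sets. It is periodic in $m$, with a period independent of $(w,x,Z)$, because the torsion elements of $\bar\Gamma$ have bounded order.

\begin{lmm}\label{positive}
There is a pair $(w,x)$ with $T_x\in\Gamma_U^*$ such that $\Theta^\Gamma_m(w,x,0)\ne0$ for every $m$.
\end{lmm}

\begin{proof}
The group $\Gamma_P/\Gamma_U$ acts properly discontinuously on $U\backslash D\cong\fv\times D_M$. The action is effective. Indeed, an element that acts trivially has the form $\exp(u)\bar\gamma$, with $\bar\gamma$ trivial on $\fv$ and on $D_M$. Then $\bar\gamma$ is trivial on $\fu$ by Lemma \ref{moment}, hence on $D$, and so $\bar\gamma=1$.

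The points with trivial stabilizer therefore form a dense open set. By Lemma \ref{moment} we can choose such a point $Uwx$ with $T_x$ rational. For this choice $v_\gamma\ne0$ in every term of \eqref{theta} except the identity term. Now replace $x$ by $a_{1/j}x$ for a large and sufficiently divisible integer $j$. This multiplies $T_x$ and every $|v_\gamma|_x^2$ by $j$, and does not change the stabilizer of $x$. For large $j$ the identity term exceeds the sum of the absolute values of all the others.
\end{proof}

\section{Localization of Bergman kernels}\label{secloc}

\subsection{Counting short loops}

Let $\nu(z,r)$ be the number of $\gamma\in\Gamma$ with $\dist(z,\gamma z)\le r$.

\begin{lmm}\label{count}
For $z=qao\in\fS$ and $r\le1$,
$$\nu(z,r)\le C\prod_{\alpha>0}\big(1+r\alpha(a)\big)^{\dim\fg_\alpha}.$$
For all $z\in D$ and $R\ge0$,
\begin{equation}\label{tail}
\sum_{\dist(z,\gamma z)\ge R\eps}|\kappa_z(\gamma)|^m\le Ce^{-cR}\,\nu(z,2\eps).
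\end{equation}
\end{lmm}

\begin{proof}
Let $N_0$ be the unipotent radical of the minimal rational parabolic subgroup. Since $\Gamma\cap N_0$ is cocompact in $N_0$, the ball $B(z,1)$ lies in $(\Gamma\cap N_0)\fS'$ for a fixed larger Siegel set $\fS'$. So the elements to be counted lie in boundedly many cosets $(\Gamma\cap N_0)\gamma_j$. Two of them in the same coset differ by some $\gamma\in\Gamma\cap N_0$ with $\dist(z,\gamma z)\le2r$. As $a^{-1}z$ is bounded, this gives $|\Ad(a^{-1})\log\gamma|\le Cr$. The first bound follows, since $\log\gamma$ lies in a fixed multiple of $\fg_\Z$.

The ball $B(z,(j+1)\eps)$ is covered by $C(j+1)^{2n}e^{Cj\eps}$ balls of radius $\eps$. Each of these contains $\gamma z$ for at most $\nu(z,2\eps)$ elements $\gamma$. By (K2), $|\kappa_z(\gamma)|^m\le e^{-cj}$ when $\dist(z,\gamma z)\ge j\eps$. Summing over the integers $j$ gives \eqref{tail}.
\end{proof}

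If $X$ is compact, this already gives $\rho_m\le Cm^n$. In the other case we obtain the following.

\begin{prop}\label{upper}
Suppose that $X$ is not compact. Then $\sup_X\rho_m\le Cm^{n+d/2}$, and for every sufficiently large constant $C_1$ the following holds on $\fS$. If $y_1\ge C_1m$, then $\rho_m(z)\le e^{-m}\sup_X\rho_m$. If $y_1\le C_1m$, then
\begin{equation}\label{upperbound}
\rho_m(z)\le Cm^n\nu(z,2\eps),\qquad\nu(z,2\eps)\le Cm^{\frac d2}\Big(\eps+\frac{y_s}m\Big).
\end{equation}
\end{prop}

\begin{proof}
The projection of $\Omega$ to $\fg_{2\epsilon_1}$ is open. It lies in $\bar\Omega$, because this projection is a limit of positive multiples of elements of $\Ad A_0$. So there is a nonzero $u_1\in\Gamma_U\cap\bar\Omega\cap\fg_{2\epsilon_1}$.

We have $y(z)=\Ad(a)y'$ with $y'$ in a fixed compact subset of $\Omega$. Hence $y(z)-cy_1u_1\in\Omega$, and $T(y(z))\ge c|T\circ\Ad a|\ge c|T|$ for $T\in\Omega^*$. Also $T(u_1)\ge1$ for $T\in\Gamma_U^*\cap\Omega^*$. Thus $T(y(z))\ge c(|T|+y_1)$ for such $T$. Summing \eqref{decay} over $T$ gives
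$$\rho_m(z)\le C^me^{-cy_1}\sup_X\rho_m,$$
which settles the case $y_1\ge C_1m$.

Now let $y_1\le C_1m$. The first inequality in \eqref{upperbound} follows from \eqref{poincare} and \eqref{tail}. For the second, apply Lemma \ref{count} with $r=2\eps$. The roots $\epsilon_i-\epsilon_j$ and $\epsilon_i$ satisfy $\alpha(a)\le C\sqrt m$, so they contribute bounded factors. The other roots are those of $\fu$. They contribute $d$ factors, each at most $C\sqrt m$, and one of these factors is $1+2\eps y_s$. The bound for the supremum follows from the two cases.
\end{proof}

\subsection{The scaling limit}

\begin{lmm}\label{parabolic}
If $\gamma\in\bG(\Q)$ has denominator $q$ and $q\,\|\Ad(a_m^{-1}\gamma a_m)\|<c\sqrt m$, then $\gamma\in\bP(\Q)$.
\end{lmm}

\begin{proof}
Conjugation by $a_m^{-1}$ multiplies the block $\fg_i\to\fg_j$ of $\Ad\gamma$ by $m^{(i-j)/2}$. For $j<i$ the entries of this block of $\Ad\gamma$ are therefore smaller than $1/q$, so they vanish. Hence $\gamma$ normalizes the Lie algebra of $\bP$.
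\end{proof}

In the next statement $m$ runs through any sequence that tends to infinity.

\begin{prop}\label{limit}
Let $(w_m,x_m,Z_m)$ be bounded, and put $z_m=z_m(w_m,x_m,Z_m)$. Suppose that each $\bar\gamma\in\bar\Gamma$ either fixes every $x_m$ or satisfies $\sqrt m\dist(\bar\gamma x_m,x_m)\to\infty$. Then
$$(2\pi)^nm^{-n-\frac d2}\rho_m(z_m)=\begin{cases}\Theta^\Gamma_m(w_m,x_m,Z_m)+o(1)&\text{if }T_{x_m}\in\Gamma_U^*,\\ o(1)&\text{if }\sqrt m\dist(T_{x_m},\Gamma_U^*)\to\infty .\end{cases}$$
\end{prop}

\begin{proof}
The points $z_m$ lie in a fixed Siegel set, with all $y_i$ comparable to $m$. Fix $R$. By \eqref{tail} and \eqref{upperbound}, the elements that move $z_m$ by more than $R\eps$ contribute $O(e^{-cR}m^{d/2})$ in absolute value to the sum in \eqref{poincare}.

Each of the other elements lies in $\Gamma_P$ by Lemma \ref{parabolic}. By (P1) its image in $\bar\Gamma$ moves $x_m$ by $O(\eps)$, so this image fixes $x_m$ when $m$ is large. The formula in the proof of Lemma \ref{gauss} then shows that the element equals $\exp(u)\gamma$, where $\gamma$ lies in a finite set of representatives for $\Gamma_U\backslash\Gamma_P$, $u\in\Gamma_U$, and $\eps u$ is bounded.

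We apply Lemma \ref{gauss} to these $O(m^{d/2})$ terms and then let $R\to\infty$. Since the Gaussian tails are uniformly small, we get
$$(2\pi)^nm^{-n-\frac d2}\rho_m(z_m)=\sum_{\substack{\gamma\in\Gamma_U\backslash\Gamma_P\\ \bar\gamma x_m=x_m}}\chi_{x_m}(\bar\gamma)^m\be(T_{x_m}(u_\gamma))\ \eps^d\sum_{u\in\Gamma_U}\be(T_{x_m}(u))f_\gamma(\eps u)+o(1).$$
By Poisson summation, $\eps^d$ times the inner sum equals $\sum_{T\in\Gamma_U^*}\widehat{f_\gamma}\big(\sqrt m\,(T-T_{x_m})\big)$. Both assertions follow.
\end{proof}

Apply the proposition to constant sequences, with $m$ in a residue class. Together with Proposition \ref{upper}, this shows that $0\le\Theta_m^\Gamma\le C$. We can therefore define
\begin{equation}\label{cm}
c_m=(2\pi)^{-n}\max_{g\in\mathcal C}\ \sup_{w,x,Z}\ \Theta_m^{g^{-1}\Gamma g}(w,x,Z),
\end{equation}
where the supremum is over the triples for which \eqref{theta} is defined. This sequence is periodic, and it is positive by Lemma \ref{positive}.

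\medskip
\noindent\textbf{Proof of Theorem \ref{thmA}.}
Proposition \ref{limit} for constant sequences gives $\sup\rho_m\ge(c_m-o(1))m^{n+d/2}$. It remains to prove the upper bound and to treat neat groups.

\smallskip
\emph{Part 1.} Suppose that $\rho_m(z_m)\ge(c_m+c)m^{n+d/2}$ along a sequence. After conjugating $\Gamma$ and passing to a subsequence, we may assume that $z_m\in\fS$. By Proposition \ref{upper} all $y_i$ are comparable to $m$. So $z_m=w_ma_mx_m'$ with $w_m\in W$ and $x'_m\in D_M$ bounded.

Pass to a subsequence such that $x_m'\to x_\infty$ and such that, for each $\bar\gamma$, the sequence $\sqrt m\dist(\bar\gamma x_m',x_m')$ is either bounded or tends to infinity. The elements of the first kind form a finite group $S$ that fixes $x_\infty$. We may also assume that one of two cases occurs:
\begin{itemize}
\item $\sqrt m\dist(T_{x'_m},\Gamma_U^*)\to\infty$. In this case put $\mathcal Y=D_M$.
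\item $T_{x_\infty}\in\Gamma_U^*$ and $T_{x_m'}=T_{x_\infty}+O(\eps)$. In this case put $\mathcal Y=\{x:T_x=T_{x_\infty}\}$.
\end{itemize}
By Lemma \ref{moment}, $\mathcal Y$ is an $S$-invariant submanifold at distance $O(\eps)$ from $x'_m$. Linearize the action of $S$ on $\mathcal Y$ at $x_\infty$ and average over $S$. This gives $S$-fixed points $x_m\in\mathcal Y$ at distance $O(\eps)$ from $x_m'$.

Now $z_m=z_m(w_m,x_m,Z_m)$ with $Z_m$ bounded, and Proposition \ref{limit} applies. It gives $\rho_m(z_m)\le(c_m+o(1))m^{n+d/2}$, a contradiction.

\smallskip
\emph{Part 2.} If $\Gamma$ is neat, then $\bar\Gamma$ is torsion free. So only $\bar\gamma=1$ occurs in \eqref{theta}, and $c_m$ is constant. The dependence on $Z$ is then through a common positive factor, which is largest at $Z=0$. Hence the supremum in \eqref{cm} is that of the theta series
$$\Theta_m^\Gamma(w,x,0)=\frac{(2\pi)^{d/2}}{\vol_x(\fu/\Gamma_U)}\sum_{\gamma\in\Gamma_U\backslash\Gamma_W}\be(T_x(u_\gamma))\,e^{-|v_\gamma|_x^2/2},$$
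where the volume is taken with respect to $|\cdot|_x$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{corS}.}
Let $\cL$ be the bundle of weight two, so that $k=2m$. We can take $\mathcal C=\{1\}$, and we have $\fv=0$ and $\Gamma_P=\Gamma_U\rtimes\mathrm{GL}_g(\Z)/\{\pm1\}$. At $x=iY$,
$$|u|_x^2=\tfrac12\tr(Y^{-1}uY^{-1}u),\qquad T_x(u)=\tfrac1{2\pi}\tr(Y^{-1}u).$$
So $T_x\in\Gamma_U^*$ exactly when $(\pi Y)^{-1}$ is the Gram matrix of an even lattice $\Lambda$. In that case \eqref{theta} has $|\Aut\Lambda|/2$ terms, all with $\chi_x(\bar\gamma)=1$. Each term is bounded in absolute value by
$$\int_\fu e^{-|u|_x^2/2}du=2^{g/2}(2\pi)^{n/2}\pi^{-n}(\det\Lambda)^{-(g+1)/2},$$
and equals this number when $w=1$ and $Z=0$. Since $\omega^n/n!=2^{n-g}\det Y^{-g-1}dX\,dY$, the function in the corollary is $2^{n-g}\rho_m$. The formula now follows from Theorem \ref{thmA}. \qed

\section{Hecke eigenforms}\label{sechecke}

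We lift $F$ to a function on $\bG(\Q)\backslash\bG(\A)$. The variety $X$ is covered by finitely many sets $\fS\times\{g_f\}$. After translating $F$ by $g_f$, it is enough to bound $F$ on $\fS\times\{1\}$. After shrinking $K_f$, we may assume that it is a product over the primes, that it preserves $\fg_\Z\otimes\widehat\Z$, and that $K_f\cap\bP(\A_f)=(K_f\cap\bW(\A_f))(K_f\cap\bM(\A_f))$.

Fix a Galois number field $\mathbb K_0$ over which $\bG$ and $\bM$ split. Call a prime $p$ \emph{split} if it is sufficiently large and splits completely in $\mathbb K_0$. For such $p$, the group $\bG(\Q_p)$ is a product of split adjoint simple groups, and $K_f$ is hyperspecial in each factor. We fix one factor $G_p$, with hyperspecial subgroup $K_p$, and we use only this factor. The corresponding factors of $\bM(\Q_p)$ and $\bW(\Q_p)$ are written $M_p$ and $W_p$.

\subsection{An amplification inequality}

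Let $\bR$ be $\bG$ or $\bM$, and let $R_p$ be $G_p$ or $M_p$ accordingly. Put $K_R=K_f\cap\bR(\A_f)$, and regard $\mathcal X_p=R_p/(R_p\cap K_p)$ as a subset of $\bR(\A_f)/K_R$. Let $\bH\subset\bR$ be a $\Q$-subgroup, and let $H_p\subset R_p$ be a reductive subgroup that contains the image of $\bH(\Q)$.

A \emph{weight} at $p$ is a finitely supported function $\alpha\ge0$ on $\mathcal X_p$ that is invariant under $H_p\cap K_p$. Put
$$\|\alpha\|^2=\sum_{h\in H_p/(H_p\cap K_p)}\ \sum_{\xi\in\mathcal X_p}\alpha(\xi)\alpha(h\xi).$$
Then $\|\alpha\|$ is the $L^2$ norm of the push-forward of $\alpha$ to $H_p\backslash R_p$. So it is monotone and satisfies the triangle inequality. If $\alpha$ is supported on the orbit $H_p\cdot1$, then $\|\alpha\|=\sum\alpha(\xi)$. We call an invariant set $\cA\subset\mathcal X_p$ \emph{free} if $h\cA\cap\cA=\emptyset$ for all $h\in H_p\setminus K_p$. In that case $\|1_\cA\|^2=|\cA|$.

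\begin{prop}\label{amplify}
Let $B\subset\bR(\R)$ be compact, let $\Xi\subset\bR(\A_f)/K_R$ be finite, and let $\cP$ be a finite set of split primes. Let $\varphi\ge0$ be a function on $\bH(\Q)\backslash\bR(\A)/K_R$ whose integral over the image of $B\times\Xi$ is at most $C$. Put
$$E(\xi)^2=\int_B\varphi(b\xi)\,db,\qquad\nu_B=\#\{\gamma\in\bH(\Q)\cap K_R:\gamma\in(BB^{-1})^2\},\qquad\sigma=|\cP|^{1/4}.$$
Suppose that for each $p\in\cP$ there are weights $\alpha_p,\beta_p$ supported in $\Xi$ such that
\begin{equation}\label{amp}
E(1)\le\sum_\xi(\alpha_p+\beta_p)(\xi)E(\xi),\qquad\alpha_p|_{H_p\cdot1}=0,\qquad\|\alpha_p\|\le C\sigma,\qquad\|\beta_p\|\le C\sigma^{-1}.
\end{equation}
Then $E(1)^2\le C\nu_B|\cP|^{-1/2}$.
\end{prop}

\begin{proof}
For $\alpha\ge0$ supported in $\Xi$, let $\tilde\alpha(\xi)=\sum_{\gamma\in\bH(\Q)\cap BB^{-1}}\alpha(\gamma\xi)$. Fix $g=g_\infty g_f\in\bR(\A)$ and consider the elements $\gamma\in\bH(\Q)$ with $\gamma g_\infty\in B$. For each of them, $\tilde\alpha(\gamma g_f)$ is at least the sum of $\alpha(\gamma'g_f)$ over all of them. So the sum of $(\alpha/\tilde\alpha)(\gamma g_f)$ over these elements is at most one. Integrating against $\varphi$ gives $\sum E^2\alpha/\tilde\alpha\le C$. By the Cauchy--Schwarz inequality,
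$$\Big(\sum_\xi\alpha(\xi)E(\xi)\Big)^2\le C\sum_{\gamma\in\bH(\Q)\cap BB^{-1}}\ \sum_\xi\alpha(\xi)\alpha(\gamma\xi).$$

If $\alpha$ is a weight at $p$, only those $\gamma$ contribute that lie in some coset $hK_R$ with $h\in H_p$. Each coset contains at most $\nu_B$ of them, so the right side is at most $C\nu_B\|\alpha\|^2$.

For $\alpha=\sum_p\alpha_p$ there are no cross terms. Indeed, if $\xi\in\mathcal X_p$ and $\gamma\xi\in\mathcal X_{p'}$ with $p'\ne p$, then $\xi\in H_p\cdot1$. Summing \eqref{amp} over $p$, we obtain
$$|\cP|E(1)\le C\nu_B^{1/2}\Big(\big(\textstyle\sum_p\|\alpha_p\|^2\big)^{1/2}+\sum_p\|\beta_p\|\Big)\le C\nu_B^{1/2}|\cP|^{3/4}.\qedhere$$
\end{proof}

\subsection{Construction of the weights}

We apply Proposition \ref{amplify} in two settings.

\smallskip
\emph{Setting I (the interior).} Here $\bR=\bG$ and $\varphi=|F|^2$. The group $H_p$ is the centralizer of a nontrivial cocharacter of $G_p$ defined over $\Z_p$. In case (a) we enlarge it to a maximal Levi subgroup. For $g\in G_p/K_p$ put $\Phi(g)=F(\,\cdot\,g)\in L^2(B)$. Then $E(\xi)=\|\Phi(\xi)\|$.

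\smallskip
\emph{Setting II (the cusp).} Here $\bR=\bM$. We fix a rational $T\in\Omega^*$, and $\bH$ and $H_p$ are its stabilizers. Let $\psi$ be the standard character of $\Q\backslash\A$, and let $F_T$ be the Fourier coefficient of $F$ along $\mathbf U(\Q)\backslash\mathbf U(\A)$ for the character $\psi\circ T$. Write $[\bW]=\bW(\Q)\backslash\bW(\A)$, and let $\delta_P(g)$ be the modulus of the action of $g$ on $\bW(\A)$ by conjugation. We put
$$\varphi(g)=\delta_P(g)^{-1}\int_{[\bW]}|F_T(wg)|^2dw,\qquad\Phi(g)=F_T(\,\cdot\,g)\in L^2\big([\bW]\times B,\ \delta_P(b)^{-1}dw\,db\big).$$
Then $E(\xi)=\delta_P(\xi)^{-1/2}\|\Phi(\xi)\|$ for $\xi\in M_p$. For $w\in W_p$ and $g\in G_p$ we have $\Phi(wg)=\tau(w)\Phi(g)$, where $\tau$ is a unitary representation of $W_p$ with central character $\psi\circ T$.

In cases (a) and (b), the components of $T$ in the simple factors are square matrices, as we recall below. The product of their determinants is, up to a constant, an integral polynomial $\Delta(T)$. It does not vanish on the open orbit $\Omega^*$. In these two cases we assume that $T$ is integral at $p$ and that $p\nmid\Delta(T)$.

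\smallskip
In both settings $\Phi(g)$ depends linearly on the right translate of $F$ by $g$. So every linear relation among these translates also holds for $\Phi$.

\begin{prop}\label{local}
Assume (a) or (c) in Setting I, and (a), (b) or (c) in Setting II. For every $\sigma\in[1,\sqrt p]$ there are weights $\alpha_p,\beta_p$ that satisfy \eqref{amp} and are supported on elements of denominator at most $p^C$.
\end{prop}

\begin{proof}
The bound on the supports will be clear from each construction.

\smallskip
\emph{Part 1: tempered forms.} Let $\lambda$ be the cocharacter that defines $H_p$ in Setting I, or the grading of $\fg$ in Setting II. Put $t=\lambda(p)$. Let $N_\lambda$ be the unipotent radical that $t$ contracts, and put $N^\circ=N_\lambda\cap K_p$ and $q=[N^\circ:tN^\circ t^{-1}]\ge p$.

The form $F$ generates an irreducible spherical representation $\pi$ of $G_p$. The operator
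$$\mathcal U=q^{-1/2}\sum_{u\in N^\circ/tN^\circ t^{-1}}\pi(ut)$$
preserves the space of vectors fixed by an Iwahori subgroup, and this space has bounded dimension. The eigenvalues of $\mathcal U$ on it are values at $t$ of Weyl conjugates of the Satake character \cite[\S2]{Ca}, so they have modulus one. By the Cayley--Hamilton theorem, $F$ is a combination of the $\mathcal U^jF$, $1\le j\le C$, with bounded coefficients. Therefore
$$\|\Phi(1)\|\le C\sum_{1\le j\le C}q^{-j/2}\sum_{\xi\in\cA_j}\|\Phi(\xi)\|,\qquad\cA_j=N^\circ t^jK_p/K_p,\quad|\cA_j|=q^j .$$

In Setting I the set $\cA_j$ is free, because the $H_p$-component in the Iwasawa decomposition $G_p=N_\lambda H_pK_p$ is unique modulo $H_p\cap K_p$. It meets $H_p\cdot1$ only in $t^j$. We put the terms at the points $t^j$ into $\beta_p$ and the other terms into $\alpha_p$. Then $\|\alpha_p\|\le C$ and $\|\beta_p\|\le Cp^{-1/2}$.

In Setting II we have $N_\lambda=W_p$ and $\delta_P(t)=q^{-1}$, so the inequality reads $E(1)\le C\sum_jE(t^j)$. Each set $\{t^j\}$ is free. It lies outside $H_p\cdot1$, since $t$ multiplies $T$ by a nontrivial power of $p$. So we can take $\beta_p=0$.

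\smallskip
\emph{Part 2: an identity in type $A$.} Here $G_p=\mathrm{PGL}(V)$ with $V=\Q_p^N$. We view $\Phi$ as a homothety invariant function of lattices, with base point $L^\circ=\Z_p^N$.

Let $e_j$ be the eigenvalue of $p^{-j(N-j)/2}$ times the operator that sums over the lattices $L\subset L'\subset p^{-1}L$ with $[L':L]=p^j$. Then $e_0=e_N=1$, and $e_{N-j}=\bar e_j$ since the two operators are adjoint on $L^2(\bG(\Q)\backslash\bG(\A))$. For a subspace $V'\subset V$ define
$$R_j(L)=p^{-\frac{j(N-1)}2}\sum_{\substack{L'\supset L,\ [L':L]=p^j\\ L'\cap V'=L\cap V'}}\Phi(L'),\qquad Q_j(L)=p^{-\frac{j(N-j)}2}\sum_{\substack{L\subset L'\subset L+p^{-1}(L\cap V')\\ [L':L]=p^j}}\Phi(L').$$
We claim that
\begin{equation}\label{id}
Q_j=\sum_{i=0}^j(-1)^ie_{j-i}R_i\qquad(0\le j\le N).
\end{equation}

The sum over all overlattices of index $p^j$ is a Hecke operator. So for $V'=0$ we have $\sum_jR_jt^j=\zeta(t)\Phi$ for a scalar power series $\zeta$. For general $V'$, the condition $L'\cap V'=L\cap V'$ says that the $\mathbb F_p$-space $(L'\cap p^{-1}(L\cap V'))/(L\cap V')$ is zero. We detect this by summing the M\"obius function $(-1)^jp^{j(j-1)/2}$ over its subspaces, where $j$ is the dimension of the subspace. This gives
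$$\sum_jR_jt^j=\zeta(t)\sum_j(-1)^jQ_jt^j .$$
The case $V'=V$ shows that $\zeta(t)^{-1}=\sum_j(-1)^je_jt^j$, and \eqref{id} follows.

Dually, for a subspace $V''$ define
$$R^*_j(L)=p^{-\frac{j(N-1)}2}\sum_{\substack{L'\subset L,\ [L:L']=p^j\\ L'+V''=L+V''}}\Phi(L'),\qquad Q^*_j(L)=p^{-\frac{j(N-j)}2}\sum_{\substack{pL+(L\cap V'')\subset L'\subset L\\ [L:L']=p^j}}\Phi(L').$$
Applying \eqref{id} to the dual lattices gives $Q_j^*=\sum_i(-1)^ie_{N-j+i}R_i^*$.

Choose $j\ge N/2$ with $|e_j|=\max_i|e_i|$, which is possible because $|e_i|=|e_{N-i}|$. In each setting we will find $V'$, $V''$ and a lattice $L^+$ such that
\begin{equation}\label{key}
\|Q_j(L^\circ)\|\le p^{-1/2}\max_{j'}\|Q^*_{j'}(L^+)\| .
\end{equation}
Dividing the two identities by $e_j$, we then obtain
\begin{equation}\label{typeA}
\|\Phi(L^\circ)\|\le\sum_{i=1}^N\|R_i(L^\circ)\|+p^{-1/2}\sum_{i=0}^N\|R_i^*(L^+)\| .
\end{equation}
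The eigenvalues do not appear in \eqref{typeA}. This is why temperedness is not needed.

\smallskip
\emph{Part 3: type $A$ in the interior.} The group $H_p$ is the stabilizer of a decomposition $V=V_1\oplus V_2$ with $L^\circ=L_1\oplus L_2$. Let the dimensions be $n_1\le n_2$. Take
$$V'=V_2,\qquad V''=V_1,\qquad L^+=L_1\oplus p^{-1}L_2 .$$
If $j>n_2$, then $Q_j=0$. Otherwise $Q_j(L^\circ)$ and $Q^*_{n_2-j}(L^+)$ are sums over the same lattices. Comparing their normalizations gives
$$Q_j(L^\circ)=p^{-n_1(j-n_2/2)}Q^*_{n_2-j}(L^+),$$
which proves \eqref{key}.

Let $\cA_i$ be the set of lattices in the sum $R_i(L^\circ)$. Then $\|1_{\cA_i}\|^2$ counts the pairs $(L',L'')$ such that $L'\in\cA_i$ and $L''=L_1''\oplus L_2$ is a sublattice of $L'$ of index $p^i$. Suppose that $[L'\cap V_1:L_1]=p^l$. There are $O(p^{l(n_1-1)})$ choices of $L'\cap V_1$, then $O(p^{(i-l)(N-1)})$ choices of $L'$, and then $O(p^{l(n_1-1)})$ choices of $L''_1$. Since $2(n_1-1)\le N-2$, we get
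$$\|p^{-i(N-1)/2}1_{\cA_i}\|\le C .$$
Only $O(p^{i(n_1-1)})$ lattices of $\cA_i$ lie in $H_p\cdot1$, and their total weight is $O(p^{-i/2})$. We put these terms into $\beta_p$, and the other terms of the first sum in \eqref{typeA} into $\alpha_p$.

The lattice $L^+$ is the translate of $L^\circ$ by a central element of $H_p$. So by duality the weights in $R_i^*(L^+)$ also have bounded norm. We add the second sum in \eqref{typeA} to $\beta_p$. Then $\|\alpha_p\|\le C$ and $\|\beta_p\|\le Cp^{-1/2}$.

\smallskip
\emph{Part 4: type $A$ in the cusp.} By (P2), the grading comes from decompositions
$$V=V_1\oplus V_0\oplus V_{-1},\qquad L^\circ=L_1\oplus L_0\oplus L_{-1},$$
with dimensions $r,n_0,r$ and $r\ge1$. The center of $W_p$ is $\Hom(V_{-1},V_1)$. So $T$ gives a map $V_1\to V_{-1}$, and $TL_1=L_{-1}$ because $p\nmid\Delta(T)$. Take
$$V'=V_1\oplus V_0,\qquad V''=V_1,\qquad L^+=L_1\oplus p^{-1}L_0\oplus L_{-1}.$$

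If $\Phi(L')\ne0$, then $\psi\circ T$ is trivial on the central elements of $W_p$ that fix $L'$. This means that $T(L'\cap V_1)$ lies in the projection of $L'$ to $V_{-1}$. So only lattices with $L'\cap V_1=L_1$ contribute to $Q_j(L^\circ)$, and only lattices that project onto $L_{-1}$ contribute to $Q^*_{j'}(L^+)$. In particular $Q_j(L^\circ)=0$ if $j>n_0$.

Now let $j\le n_0$ and $j'=n_0-j$. For $L_0\subset\Lambda\subset p^{-1}L_0$ with $[\Lambda:L_0]=p^j$, put $L_\Lambda=L_1\oplus\Lambda\oplus L_{-1}$. The lattices that contribute to $Q_j(L^\circ)$ form the orbits of the $L_\Lambda$ under $\Hom(L_0,L_1)\subset W_p$, each of size $p^{rj}$. Those that contribute to $Q^*_{j'}(L^+)$ form their orbits under $\Hom(L_{-1},p^{-1}L_0)$, each of size $p^{rj'}$. Let $\Pi$ and $\Pi^+$ be the averages of $\tau$ over these two groups. Since $N=n_0+2r$,
$$Q_j(L^\circ)=p^{-jj'/2}\sum_\Lambda\Pi\,\Phi(L_\Lambda),\qquad Q^*_{j'}(L^+)=p^{-jj'/2}\sum_\Lambda\Pi^+\Phi(L_\Lambda).$$

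By the Stone--von Neumann theorem, $\tau$ is a multiple of the Schr\"odinger representation on $L^2(\Hom(V_{-1},V_0))$. In that model $\Hom(V_{-1},V_0)$ acts by translations and $\Hom(V_0,V_1)$ acts by characters. The vector $\Phi(L_\Lambda)$ is fixed by $\Hom(L_{-1},\Lambda)$ and by $\Hom(\Lambda,L_1)$, and each of these groups is the annihilator of the other. Hence $\Phi(L_\Lambda)=\phi_\Lambda\otimes s_\Lambda$, where $\phi_\Lambda$ is the characteristic function of $\Hom(L_{-1},\Lambda)$ and $s_\Lambda$ lies in the multiplicity space. We have
$$\Pi\phi_\Lambda=\phi_{L_0},\qquad\Pi^+\phi_\Lambda=p^{-rj'}\phi_{p^{-1}L_0},\qquad\|\phi_{p^{-1}L_0}\|=p^{rn_0/2}\|\phi_{L_0}\| .$$
So $\|Q_j(L^\circ)\|=p^{-r(j-n_0/2)}\|Q^*_{j'}(L^+)\|$, which proves \eqref{key}.

Let $\cA_i\subset\mathcal X_p$ be the set of lattices $L_1\oplus L_0\oplus L'_{-1}$ with $L'_{-1}\supset L_{-1}$ of index $p^i$. The lattices in $R_i(L^\circ)$ form the orbits of these under $\Hom(L_{-1},L_1\oplus L_0)$. The orbit of $\xi\in\cA_i$ has size $p^{i(N-r)}=\delta_P(\xi)^{-1}$. Therefore
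$$\|R_i(L^\circ)\|\le p^{-i(r-1)/2}\sum_{\xi\in\cA_i}E(\xi),\qquad|\cA_i|\le Cp^{i(r-1)} .$$
The set $\cA_i$ is free, because an element of $H_p$ that preserves $L_1$ and $L_0$ also preserves $L_{-1}=TL_1$. For $i\ge1$ it misses $H_p\cdot1$, because $L'_{-1}\ne TL_1$.

The same bounds hold for $R_i^*(L^+)$, with the free set of lattices $L_1'\oplus p^{-1}L_0\oplus L_{-1}$, where $L_1'\subset L_1$ has index $p^i$. Here we use that $\delta_P=1$ at $L^+$. So the two sums in \eqref{typeA} give weights with $\|\alpha_p\|\le C$ and $\|\beta_p\|\le Cp^{-1/2}$.

\smallskip
\emph{Part 5: the symplectic group in the cusp.} Here $\bP$ is the Siegel parabolic subgroup. So $V=V_1\oplus V_{-1}$ is a sum of Lagrangian subspaces, and $T$ is a quadratic form on $V_1$ for which $L_1=\Z_p^g$ is self-dual. Let $e$ be the eigenvalue of $p^{-g(g+1)/4}$ times the operator that sums over the lattices $L'$ with $L'/L$ Lagrangian in $p^{-1}L/L$.

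For $0\le i\le g$ let $\cO_i\subset\mathcal X_p$ be the set of lattices $\Lambda\oplus p^{-1}\Lambda^\vee$ with $L_1\subset\Lambda\subset p^{-1}L_1$ and $[\Lambda:L_1]=p^i$. Each $\xi\in\cO_i$ has $p^{(g-i)(g-i+1)/2}$ translates under $W_p$ in the Hecke sum at $L^\circ$, and $\delta_P(\xi)=p^{(g+1)(2i-g)/2}$. So when we bound the Hecke sum in terms of $E$, it becomes the weight
$$\sum_{i=0}^g\omega_i,\qquad\omega_i=p^{-i(g-i)/2}1_{\cO_i}.$$

We claim that $\|\omega_i\|\le C$. The number $\|1_{\cO_i}\|^2$ is at most the number of pairs $(\Lambda,L_1'')$, where $L_1''$ is self-dual for $T$ and $L_1+L_1''\subset\Lambda\subset p^{-1}(L_1\cap L_1'')$. Let $[L_1+L_1'':L_1]=p^l$. The lattice $L_1''$ is determined by an isotropic $l$-space modulo $p$ and an alternating $l\times l$ matrix over $\mathbb F_p$. So there are $O(p^{l(g-l-1)})$ choices of $L_1''$. Then $\Lambda$ corresponds to an $(i-l)$-dimensional subspace of $\mathbb F_p^{g-2l}$, which leaves $O(p^{(i-l)(g-i-l)})$ choices. The product is $O(p^{i(g-i)-l})$, and the claim follows.

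If $|e|\ge\sigma$, the eigenvalue equation at $L^\circ$ gives \eqref{amp} with $\alpha_p=0$ and $\beta_p=|e|^{-1}\sum_i\omega_i$.

Suppose that $|e|<\sigma$. We have $\cO_0=\{t\}$ and $\cO_g=\{t^{-1}\}$ for a central element $t$ of $M_p$. In the eigenvalue equation at $t$, the term with $i=g$ is the single value $\Phi(1)$. Solving for it gives
$$E(1)\le|e|E(t)+\sum_{i<g}\sum_\xi\omega_i(\xi)E(t\xi).$$
Every point on the right has $\delta_P<1$, whereas $\delta_P=1$ on $H_p$. So the right side defines $\alpha_p$ with $\|\alpha_p\|\le C\sigma$, and we take $\beta_p=0$.
\end{proof}

\subsection{The sup-norm bound}

In the interior we need many primes that split in a field depending on the point. A classical argument of Chebyshev is enough.

\begin{lmm}\label{primes}
Let $f\in\Z[t]$ be monic of degree $l\ge1$. Let $x$ be an integer, large in terms of $l$, such that all roots of $f$ have modulus at most $x/2$. Then more than $x^{1/2}$ primes divide $\mathcal F=\prod_{x<j\le2x}|f(j)|$, and all of them are at most $(3x)^l$.
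\end{lmm}

\begin{proof}
We have $(x/2)^l\le|f(j)|\le(3x)^l$. Fix a prime $p$ and a root $\vartheta\in\bar\Q_p$, and choose $j_0$ so that $v_p(j_0-\vartheta)$ is largest. Then $v_p(j-\vartheta)\le v_p(j-j_0)$ for $j\ne j_0$, and so
$$\sum_jv_p(j-\vartheta)\le\frac x{p-1}+\frac{l\log3x}{\log p}.$$
If at most $x^{1/2}$ primes divide $\mathcal F$, Mertens' estimate gives $\log\mathcal F\le(\frac12+o(1))\,lx\log x$. This contradicts $\mathcal F\ge(x/2)^{lx}$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmB}.}
Part 1 proves the bound on compact sets, which also settles the theorem when $X$ is compact. Part 2 treats noncompact $X$.

\smallskip
\emph{Part 1.} Assume (a) or (c). Let $z$ lie in a fixed compact subset of $D$, and let $B=\{g\in G:\dist(go,z)\le\eps\}$. Let $J_z\in\fg$ be the element that defines the complex structure at $z$. Every $\gamma\in BB^{-1}$ is bounded and satisfies $|\Ad(\gamma)J_z-J_z|\le C\eps$.

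Let $\mathfrak z(q)\subset\fg_\Q$ be the subspace fixed by all $\gamma\in\bG(\Q)\cap BB^{-1}$ of denominator at most $q$. It is the kernel of an integer matrix of bounded size with entries $O(q)$, and this matrix sends $J_z$ to a vector of length $O(q\eps)$. By Cramer's rule, $\mathfrak z(q)$ has a basis of integral vectors of length at most $q^C$, and its real span is within $q^C\eps$ of $J_z$.

The value of the Killing form at $J_z$ is a nonzero constant. So there is $\eta_0>0$ such that the Killing form does not vanish on $\mathfrak z(q)$ for $q\le m^{\eta_0}$. In this range $\mathfrak z(q)$ contains an element $Y\in\fg_\Z$ that is not nilpotent and has length at most $q^C$.

Let $A$ be a large constant, to be chosen below. The spaces $\mathfrak z(q)$ decrease as $q$ grows. Hence one of the numbers $q=m^{\eta_0A^{-i}}$, $1\le i\le\dim\fg+1$, satisfies
\begin{equation}\label{stable}
\mathfrak z(q)=\mathfrak z(q^A).
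\end{equation}
Fix this $q$ and the corresponding $Y$, and let $\bH$ be the centralizer of $Y$.

The field generated by $\mathbb K_0$ and the eigenvalues of $\ad Y$ is Galois of bounded degree. It has an integral primitive element whose conjugates have modulus at most $q^C$. Apply Lemma \ref{primes} to its minimal polynomial $f$, with $q\le x\le q^C$. Discard the primes below $x^{1/3}$. Also discard the $O(\log x)$ primes that divide the discriminant of $f$ or the norm of a nonzero difference of eigenvalues of $\ad Y$. The remaining primes split completely in the field. Let $\cP$ consist of $\lfloor x^{1/3}\rfloor$ of them.

Let $p\in\cP$. The eigenvalues of $\ad Y$ on the Lie algebra of $G_p$ lie in $\Z_p$, and distinct ones are distinct modulo $p$. They are not all zero, because the simple factors of $\bG$ are Galois conjugate. So the generalized eigenspaces grade this Lie algebra over $\Z_p$. Composing with a nonzero homomorphism from the group generated by the eigenvalues to $\Z$, we get a nontrivial cocharacter over $\Z_p$ that commutes with $\bH(\Q)$. Thus we are in Setting I.

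Proposition \ref{local} provides weights. Let $\Xi$ be the union of their supports. Its elements have denominators at most $q^{C_2}$, where $C_2$ does not depend on $A$. Choose $A=2C_2$. By \eqref{stable}, every element of $\bG(\Q)$ that maps a point of $B\times\Xi$ into $B\times\Xi$ lies in $\bH(\Q)$. So the image of $B\times\Xi$ modulo $\bH(\Q)$ injects into $\bG(\Q)\backslash\bG(\A)/K_f$, and the integral of $|F|^2$ over it is bounded. Also $\nu_B\le C$. By \eqref{mean} and Proposition \ref{amplify},
$$|F(z)|^2\le Cm^nE(1)^2\le Cm^nq^{-1/6}\le Cm^{n-\delta}.$$

\smallskip
\emph{Part 2.} Let $X$ be noncompact, let $z\in\fS$, and let $\eta>0$ be small. If $y_1\ge C_1m$ or $y_s\le m^{1-\eta}$, Proposition \ref{upper} gives $|F(z)|^2\le Cm^{n+d/2-\eta}$. Otherwise $z=wa_mlo$, where $w\in W$, $l\in M$ and $\|\Ad l^{\pm1}\|\le Cm^\eta$. Put
$$B=\{b\in M:\dist(bo,a_mlo)\le1\},$$
and write $E_T$ for the function $E$ of Setting II.

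The ball $B(z,\eps)$ lies in $WBo$. It maps to $\Gamma_W\backslash WBo$ with multiplicity at most $\nu(z,2\eps)\le Cm^{d/2}$. By \eqref{mean} and Parseval's identity,
\begin{equation}\label{slab}
|F(z)|^2\le Cm^{n+\frac d2}\sum_{T\in\Gamma_U^*\cap\Omega^*}E_T(1)^2 .
\end{equation}
On $WBo$ we have $T(y)\ge cm^{1-\eta}|T|$. By \eqref{decay} and Proposition \ref{upper}, the terms with $|T|>m^{2\eta}$ contribute $O(e^{-m})$. There are $O(m^{2d\eta})$ other terms. Fix one such $T$.

Let $\cP$ be the set of split primes in $[m^{\eta_1},2m^{\eta_1}]$. In cases (a) and (b), omit the $O(1)$ primes among them that divide $\Delta(T)$. By Chebotarev's theorem for $\mathbb K_0$, we have $|\cP|\ge m^{\eta_1/2}$. Let $\Xi$ be the union of the supports of the weights from Proposition \ref{local}. We choose $\eta_1>0$, independently of $\eta$, so that the denominators in $\Xi$ are at most $m^{1/8}$.

Consider the set
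$$\mathcal D=\bP(\Q)\bW(\A)(B\times\Xi)KK_f\subset\bG(\A).$$
Suppose that $\gamma\in\bG(\Q)$ maps a point of $\mathcal D$ into $\mathcal D$. Multiply $\gamma$ on both sides by elements of $\bP(\Q)$, and use the compactness of $[\bW]$. We may then assume that $\gamma$ has denominator at most $Cm^{1/4}$ and that $\|\Ad(a_m^{-1}\gamma a_m)\|\le Cm^{2\eta}$. By Lemma \ref{parabolic}, $\gamma\in\bP(\Q)$. So $\bP(\Q)\backslash\mathcal D$ injects into $\bG(\Q)\backslash\bG(\A)$. Parseval's identity and unfolding the orbit of $T$ give
$$C\ge\int_{\bP(\Q)\backslash\mathcal D}|F|^2=\int_{\bP(\Q)\backslash\mathcal D}\sum_{T'}|F_{T'}|^2\ge\int_{\bW(\Q)\bH(\Q)\backslash\mathcal D}|F_T|^2 .$$
In Iwasawa coordinates the last integral is a constant times the integral of $\varphi$ over the image of $B\times\Xi$. So Proposition \ref{amplify} applies.

The element $a_m$ is central in $M$. Hence the elements counted by $\nu_B$ are integer matrices with entries $O(m^{2\eta})$, and $\nu_B\le m^{C\eta}$. It follows that $E_T(1)^2\le Cm^{C\eta-\eta_1/4}$. Inserting this into \eqref{slab}, we obtain
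$$|F(z)|^2\le Cm^{n+\frac d2+C\eta-\frac{\eta_1}4}.$$
Choosing $\eta$ small in terms of $\eta_1$ completes the proof. \qed

\end{document}
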